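\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\D}{div}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Weak solutions at the Beale--Kato--Majda threshold]{Uniqueness and nonuniqueness of weak solutions at the Beale--Kato--Majda threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

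\begin{abstract}
We study weak solutions of the incompressible Euler and Navier--Stokes equations on $\TT^d$, $d\ge 2$, that are only assumed to be square integrable in space-time. The Beale--Kato--Majda condition $\omega\in L^1_tL^\infty$ prevents the breakdown of smooth solutions, and it has been an open question whether it gives uniqueness for such weak solutions. We prove that it does, as does the weaker condition $\int\sup_j\|\Delta_j\omega\|_\infty\,dt<\infty$. The result is sharp: uniqueness fails for every smooth datum if the supremum is moved outside the integral, as in Planchon's criterion, and it fails in $L^1_tC^\psi$ for every modulus of continuity $\psi$ weaker than Lipschitz. The proofs rest on an endpoint interpolation inequality and on a convex integration scheme whose perturbations are concentrated in time.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the incompressible Euler ($\nu=0$) or Navier--Stokes ($\nu>0$) system on the torus $\TT^d=\RR^d/\ZZ^d$, $d\geq 2$,
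\begin{equation}\label{eq:NS}
\begin{cases}
\partial_t u-\nu\Delta u+\D(u\otimes u)+\nabla p=0,\\
\D u=0,\\
u|_{t=0}=u_0,
\end{cases}
\end{equation}
with a divergence-free datum $u_0\in L^2(\TT^d)$. The vorticity is $\omega=\nabla u-(\nabla u)^T$.

The equation makes sense as soon as $u$ is square integrable. A \emph{weak solution} is a divergence-free field $u\in L^2((0,T)\times\TT^d)$ such that
\begin{equation}\label{eq:weak}
\int_0^T\!\!\int_{\TT^d}u\cdot(\partial_t\varphi+\nu\Delta\varphi)+u\otimes u:\nabla\varphi\,dx\,dt=-\int_{\TT^d}u_0\cdot\varphi(0)\,dx
\end{equation}
for all divergence-free $\varphi\in C_c^\infty([0,T)\times\TT^d)$. The energy of $u$ is not assumed to be bounded. We ask what the following classical criterion says about this class.

\begin{theorem}[Beale--Kato--Majda \cite{BKM}, Kozono--Ogawa--Taniuchi \cite{KOT}]
A smooth solution of \eqref{eq:NS} on $[0,T)$ extends smoothly past $T$ if
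\begin{equation}\label{eq:BKM}
\int_0^T\|\omega(t)\|_{\infty}\,dt<\infty,
\end{equation}
or, more generally, if the Littlewood--Paley blocks of its vorticity satisfy
\begin{equation}\label{eq:KOT}
\int_0^T\sup_{j}\|\Delta_j\omega(t)\|_{\infty}\,dt<\infty .
\end{equation}
\end{theorem}

For the Euler equations Planchon \cite{Pl} showed that the supremum may be taken after integrating in time. In particular, a smooth solution extends past $t_0$ if
\begin{equation}\label{eq:Pl}
\lim_{h\to0^+}\ \sup_j\int_{t_0-h}^{t_0}\|\Delta_j\omega(t)\|_\infty\,dt=0 .
\end{equation}

Cheskidov and Luo \cite{CL22} constructed nonunique weak solutions in $L^1_tW^{1,q}$ for each $q<\infty$. In the remark following their main theorem they record that the endpoint is not understood.

\begin{question}\label{q:main}
Does the Beale--Kato--Majda condition \eqref{eq:BKM} imply uniqueness for $L^2_{t,x}$ weak solutions?
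\end{question}

The answer is yes. It remains yes under \eqref{eq:KOT} and becomes no under \eqref{eq:Pl}.

\begin{theorem}\label{thm:short}
Let $d\ge2$ and $\nu\ge0$.
\begin{enumerate}
\item Two weak solutions of \eqref{eq:NS} that have the same datum and both satisfy \eqref{eq:KOT} are equal.
\item Let $\psi$ be a modulus of continuity with $\psi(r)/r\to\infty$ as $r\to0$. Every smooth datum admits infinitely many weak solutions in $L^1(0,T;C^\psi(\TT^d))$ that satisfy \eqref{eq:Pl} at every $t_0\in(0,T]$.
\end{enumerate}
\end{theorem}

\subsection{Background and main results}

Uniqueness theorems with the scaling of \eqref{eq:BKM} have a long history, but they come with a bound on the solution that is uniform in time. Yudovich proved uniqueness for the planar Euler equations when the vorticity is bounded \cite{Y63}, and later when its $L^p$ norms grow slowly in $p$, for instance like $\log p$ \cite{Y95}. Chen, Miao and Zhang \cite{CMZ} proved uniqueness under \eqref{eq:KOT} for three-dimensional Navier--Stokes solutions in $L^\infty_tL^2\cap L^2_tH^1$. De Rosa, Inversi and Stefani \cite{DIS} treated admissible Euler solutions with exponentially integrable strain. For $L^2_{t,x}$ solutions, uniqueness under the Ladyzhenskaya--Prodi--Serrin conditions goes back to \cite{FJR}, and it depends on the viscosity.

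In the other direction, weak Euler solutions with compact support in time were found by Scheffer \cite{Sch} and Shnirelman \cite{Shn}. De Lellis and Sz\'ekelyhidi \cite{DS09,DS13} brought convex integration to this problem, and Buckmaster and Vicol \cite{BV} extended it to $\nu>0$. The following counterexamples come closest to \eqref{eq:BKM}.

\begin{enumerate}
\item \cite{CL22} (Cheskidov and Luo): $u\in L^1_tW^{1,q}\cap L^p_tL^\infty$ for given $q<\infty$ and $p<2$, with $\nu\ge0$ and smooth data.
\item \cite{CDP} (Cheskidov, Dai and Palasek): solutions that leave a classical one at time $T_*$ with $\|\nabla u(t)\|_\infty\le C/(t-T_*)$, and for which $\|\nabla u\|_\infty$ misses $L^1_t$ by a power of a double logarithm, with $\nu>0$ and smooth data.
\item \cite{CLY} (Chen, Liu and Yin): nonunique mild solutions from small rough data in $\dot B^{-1}_{\infty,q}$, $q>2$, with $\nu>0$.
\item \cite{CZZ} (Cheskidov, Zeng and Zhang): nonunique admissible solutions from rough data in $C^{1-\kappa}$ or $W^{1,p}$, with $\nu=0$.
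\end{enumerate}

Our first result removes the uniform-in-time hypothesis from the positive theory. The energy bound is now part of the conclusion.

\begin{theorem}\label{thm:rigid}
Let $d\ge2$, $\nu\ge0$, and let $u$ be a weak solution of \eqref{eq:NS} satisfying \eqref{eq:KOT}. After modification on a null set of times, $u$ has the following properties.
\begin{enumerate}
\item $u\in C([0,T];L^2)\cap C((0,T];C^\beta)$ for all $0<\beta<1$. If $\nu=0$, then $u\in C([0,T];C^\beta)$.
\item $\|u(t)\|_2^2+2\nu\int_0^t\|\nabla u\|_2^2\,dt'=\|u_0\|_2^2$ for all $t\in[0,T]$, the integral being omitted if $\nu=0$.
\item No other weak solution with datum $u_0$ satisfies \eqref{eq:KOT}.
\item If $u_0$ is smooth, then $u\in C^\infty([0,T]\times\TT^d)$.
\end{enumerate}
\end{theorem}

Our second result shows that several ways of relaxing the hypothesis fail at once, even with a smallness assumption. For a function $\Theta:[1,\infty)\to[1,\infty)$, the Yudovich norm is
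\[
\|f\|_{Y^\Theta}=\sup_{1\le p<\infty}\frac{\|f\|_p}{\Theta(p)} .
\]

\begin{theorem}\label{thm:flex}
Let $d\ge2$, $\nu\ge0$, $\delta>0$, and suppose $\Theta(p)\to\infty$ as $p\to\infty$. Let $O$ be an open interval with closure in $(0,T)$. Let $v\in C^\infty([0,T]\times\TT^d)$ be a divergence-free field with constant mean that solves the equations \eqref{eq:NS} for $t$ outside a compact subset of $O$. Then there is a weak solution $u$ with datum $v(0)$ and the following properties.
\begin{enumerate}
\item $u(t)=v(t)$ for $t\notin O$, and $u(t)\in C^\infty(\TT^d)$ for almost every $t$.
\item $\displaystyle\sup_j\int_0^T\|\Delta_j\nabla(u-v)\|_\infty\,dt\le\delta$ and $\displaystyle\lim_{j\to\infty}\int_0^T\|\Delta_j\nabla u\|_\infty\,dt=0$.
\item $\displaystyle\sup_{s>0}\,s\,\big|\{t:\|\nabla(u-v)(t)\|_\infty>s\}\big|\le\delta$.
\item $\displaystyle\int_0^T\|\nabla(u-v)\|_{Y^\Theta}\,dt\le\delta$.
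\end{enumerate}
\end{theorem}

Theorem \ref{thm:short} is a consequence of these two statements.

\begin{proof}[Proof of Theorem \ref{thm:short}]
Part (1) is contained in Theorem \ref{thm:rigid}. For part (2) put
\[
\Theta(p)=\max\Big\{1,\inf_{0<r\le e^{-p}}\psi(r)/r\Big\},
\]
which tends to infinity. Morrey's inequality holds with a uniform constant for $p\ge2d$. If $r=|x-y|\le e^{-2d}$ and $p=\log(1/r)$, it gives
\[
|f(x)-f(y)|\lesssim r^{1-d/p}\|\nabla f\|_p\lesssim (r+\psi(r))\|\nabla f\|_{Y^\Theta}.
\]
Hence the solutions of Theorem \ref{thm:flex} lie in $L^1_tC^\psi$. They satisfy \eqref{eq:Pl}, since the limit in (2) controls all but finitely many $j$.

Let $\bar v$ be the local smooth solution with datum $u_0$, and let $\bar u$ be the mean of $u_0$. Take a smooth cutoff $\zeta(t)$ that equals $1$ near $0$, vanishes near $T$, and is supported in the lifespan of $\bar v$. Take a divergence-free, mean-zero $\Psi\in C_c^\infty((0,T)\times\TT^d)$ with $\|\nabla\Psi\|_{L^1_tY^\Theta}=1$. Theorem \ref{thm:flex}, applied with $\delta=1/3$ to $v=\bar u+\zeta(\bar v-\bar u)+n\Psi$, produces a different solution for each $n\in\NN$.
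\end{proof}

\begin{remark}
We add some comments on the two theorems.
\begin{enumerate}
\item Weak solutions are unique in the class $\nabla u\in L^1_tY^\Theta$, with $\Theta$ nondecreasing, if and only if $\Theta$ is bounded. They are unique in $L^1_tC^\psi$, with $\psi$ concave, if and only if $\psi(r)=O(r)$. In particular, uniqueness fails in the log-Lipschitz class, although every field in that class has a unique flow.
\item Let $d=2$ and $\nu=0$, and assume \eqref{eq:BKM}. Then $\omega(s)$ is bounded for some $s$. Uniqueness forward and backward from $s$ identifies $u$ with a solution of \cite{Y63}, so that $\omega\in L^\infty_{t,x}$. Thus Yudovich's first theorem survives the change from $L^\infty_t$ to $L^1_t$. By Theorem \ref{thm:flex}, his second theorem \cite{Y95} does not.
\item For $\nu>0$, Theorem \ref{thm:rigid} says that $u$ is a Leray--Hopf solution that is bounded away from $t=0$, and hence smooth there.
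\item Theorem \ref{thm:flex} asserts no energy inequality, so it is consistent with weak-strong uniqueness. We do not address the Lorentz classes $\nabla u\in L^{1,q}_tL^\infty$ with $1<q<\infty$.
\end{enumerate}
\end{remark}

\subsection{The time-integrated stress}

Under \eqref{eq:BKM} neither $|u|^2|\nabla u|$ nor $|u||\omega|$ is known in advance to be integrable. So the energy method and the vorticity equation are both unavailable. Duality would call for Lipschitz test functions, and the pressure does not preserve Lipschitz bounds. What we do control is the time integral of $u\otimes u$, in $L^1$.

Suppose first that $\nu=0$ and $u_0=0$. Then $u(t)=-\PP\D F(t)$ with $F(t)=\int_0^tu\otimes u$, where $\PP$ is the Leray projection. Lemma \ref{lem:interp} implies the endpoint inequality
\begin{equation}\label{eq:model}
\|\PP\D F\|_2^2\lesssim\|\PP\D F\|_{B^1_{\infty,\infty}}\|F\|_1 .
\end{equation}
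There is no logarithmic loss, although $\PP$ is unbounded on $L^1$. Therefore $E(t)=\int_0^t\|u\|_2^2$ satisfies
\begin{equation}\label{eq:gronwall}
E'\lesssim\|u\|_{B^1_{\infty,\infty}}E,
\end{equation}
and $u=0$. Inequality \eqref{eq:model} is a negative-order relative of the improved Gagliardo--Nirenberg inequalities of Cohen, Dahmen, Daubechies and DeVore \cite{CDDD} and Ledoux \cite{Le}. As in \cite{CDDD} it comes from a weak-type bound across scales, which we prove by a covering argument of the kind used in \cite{BVY}.

For general data we apply a weighted form of \eqref{eq:model} at each scale $2^{-J}$, in a frame that moves with the low frequencies of $u$. Frames carried by a mollified velocity are a known tool in regularity theory; see Vasseur \cite{Va}. Our frame is only translated, so the possibly unbounded strain never deforms it.

\subsection{Convex integration with small steps}

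For Theorem \ref{thm:flex} we construct smooth solutions of the Reynolds system
\begin{equation}\label{eq:NSR}
\partial_tu-\nu\Delta u+\PP\D(u\otimes u)=\PP\D R,\qquad \D u=0,
\end{equation}
whose symmetric stresses $R$ tend to zero in $L^1_{t,x}$. We use the localized plane waves of \cite{DS09}, and spatial concentration to control the viscous term as in \cite{BV}. We also use the temporal concentration and the temporal corrector introduced by Cheskidov and Luo \cite{CL21,CL22}.

The usual way of cancelling the stress does not give small norms here. A wave of amplitude $U$ and frequency $\lambda$ that lasts for a time $\tau$ has $L^1_tW^{1,\infty}$ norm $\ep=U\lambda\tau$. It supplies a time-integrated stress $U^2\tau$. Switching it on and off creates a new stress of size $U/\lambda=\ep^{-1}U^2\tau$, which is larger than the one supplied when $\ep$ is small.

To get around this we choose the switching stress to be a pointwise multiple of the old stress, with a factor of zero time mean. It then only moves the old stress in time and leaves its $L^1_{t,x}$ norm unchanged. The quadratic term removes a fraction $c\ep$ of that norm, which is the rate in \eqref{eq:gronwall}. Steps with $\ep_n\to0$ and $\sum\ep_n=\infty$ remove the whole stress. Each burst is given its own frequency and amplitude, so the costs do not accumulate in items (2) and (3) of Theorem \ref{thm:flex}.

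\subsection{Organization of the paper}
\begin{itemize}
\item Section \ref{sec:pre} fixes notation and collects elementary tools.
\item Section \ref{sec:main} derives Theorems \ref{thm:rigid} and \ref{thm:flex} from Propositions \ref{prop:rigid} and \ref{prop:flex}.
\item Sections \ref{sec:interp} and \ref{sec:rigid} contain the interpolation inequality and the proof of Proposition \ref{prop:rigid}.
\item Section \ref{sec:blocks} constructs the building blocks. Sections \ref{sec:def}, \ref{sec:pert} and \ref{sec:stress} prove Proposition \ref{prop:flex}.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
\begin{itemize}
\item Functions on $\TT^d$ are identified with periodic functions on $\RR^d$, and convolutions are taken over $\RR^d$. Functions with compact support in $(0,1)^d$ are extended periodically.
\item $\|\cdot\|_r$ is the norm of $L^r(\TT^d)$, and $\|f\|_{C^N}=\sum_{k\le N}\|\nabla^kf\|_\infty$. We write $\supp_t$ for the support in time.
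\item Matrices carry the Frobenius product $A:B$ and norm $|A|$. Our convention is that $\D(f\otimes g)=f\cdot\nabla g$ when $\D f=0$.
\item $\PP$ is the orthogonal projection onto divergence-free fields of zero mean.
\item Constants implicit in $\lesssim$ depend only on $d$, unless a subscript shows otherwise.
\end{itemize}

\subsection{Littlewood--Paley blocks and their kernels}
Fix a smooth radial function $0\le\phi\le1$ that equals $1$ for $|\xi|\le1/2$ and is supported in $|\xi|<1$. For $j\ge0$ let $S_j$ multiply the Fourier coefficient at $k\in\ZZ^d$ by $\phi(2^{-j}k)$, and let $\Delta_j=S_{j+1}-S_j$. Then $S_0f$ is the mean of $f$, and $\Delta_jf$ has frequencies $2^{j-1}\le|k|<2^{j+1}$. We set
\[
\|f\|_{B^\beta_{r,q}}=\big\|\big(2^{\beta j}\|\Delta_jf\|_r\big)_{j\ge0}\big\|_{\ell^q}.
\]
Modulo constants, $B^0_{2,2}=L^2$ and $B^\beta_{\infty,\infty}=C^\beta$ for $0<\beta<1$. For divergence-free fields $\|\Delta_j\omega\|_\infty$ is comparable to $2^j\|\Delta_ju\|_\infty$. So \eqref{eq:KOT} means that $u\in L^1_tB^1_{\infty,\infty}$.

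We use the weights
\[
K(y)=(1+|y|)^{-d-3},\qquad L=K^2,\qquad K_j=2^{jd}K(2^j\cdot),\qquad L_j=2^{jd}L(2^j\cdot).
\]

\begin{lemma}\label{lem:kernel}
Uniformly in $j\ge0$ and $t\ge0$, the following pointwise bounds hold:
\[
|e^{t\Delta}\Delta_j\PP\D F|\lesssim2^jL_j*|F|,\qquad |e^{t\Delta}\Delta_jf|\lesssim L_j*|\Delta_jf| .
\]
\end{lemma}
\begin{proof}
After rescaling by $2^j$, the symbol of $2^{-j}e^{t\Delta}\Delta_j\PP\D$ is $e^{-c|\xi|^2}$, with $c\ge0$, times a fixed smooth function supported in an annulus. Its derivatives are bounded uniformly in $c$, so its inverse Fourier transform is $O(L)$. For the second bound, use in the same way an annular cutoff equal to $1$ on the frequencies of $\Delta_jf$.
\end{proof}

Let $u$ be a weak solution. Testing \eqref{eq:weak} with single Fourier modes shows that each Fourier coefficient of $u$ agrees almost everywhere with an absolutely continuous function on $[0,T]$. We always use this representative, which defines a distribution $u(t)$ for every $t$. It has constant mean, satisfies $u(0)=u_0$, and
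\begin{equation}\label{eq:block}
\partial_t\Delta_ju-\nu\Delta\Delta_ju=-\Delta_j\PP\D(u\otimes u)\qquad\text{for a.e. }t .
\end{equation}

\subsection{The antidivergence operator and oscillations}
For a smooth vector field $f$ set
\[
\mathcal Rf=\Delta^{-1}\big(\nabla\PP f+(\nabla\PP f)^T\big),
\]
a variant of the operator in \cite{DS13}. The matrix $\mathcal Rf$ is smooth and symmetric, and $\PP\D\mathcal Rf=\PP f$.

\begin{lemma}\label{lem:osc}
Let $h\in L^\infty(\RR)$ be periodic with mean $\bar h$, and let $\zeta$ be a unit vector. As $\kappa\to\infty$, $h(\kappa\zeta\cdot x)$ converges to $\bar h$ weakly-$*$ in $L^\infty(\RR^d)$. If $h$ is smooth, $\bar h=0$ and $f\in C_c^\infty((0,1)^d;\RR^d)$, then
\[
\|\mathcal R\big(h(\kappa\zeta\cdot x)f\big)\|_2\to0 .
\]
\end{lemma}
\begin{proof}
The first claim is the Riemann--Lebesgue lemma in the variable $\zeta\cdot x$. The second follows because $\mathcal R$ is a multiplier of order $-1$, and hence is compact on $L^2(\TT^d)$.
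\end{proof}

\section{The main propositions and proofs of Theorems \ref{thm:rigid} and \ref{thm:flex}}\label{sec:main}

\subsection{Propagation of regularity and the iteration step}
The point of the first proposition is that its left-hand side is not assumed to be finite.

\begin{proposition}\label{prop:rigid}
For $-1<\beta<1$ there is $\ep_\beta>0$, depending only on $d$ and $\beta$, with the following property. Let $\nu\geq0$, let $u$ be a weak solution, and let $I=[s,s']\subset[0,T]$ satisfy $\int_I\|u\|_{B^1_{\infty,\infty}}dt\le\ep_\beta$. Then, for all $r,q\in[1,\infty]$,
\begin{equation}\label{eq:prop}
\Big\|\Big(2^{\beta j}\sup_{t\in I}\|\Delta_ju(t)\|_r\Big)_{j\ge0}\Big\|_{\ell^q}\le4\|u(s)\|_{B^\beta_{r,q}} .
\end{equation}
\end{proposition}

In the second proposition, $\nu$, $\Theta$ and $O$ are as in Theorem \ref{thm:flex}.

\begin{proposition}\label{prop:flex}
There are $\ep_0,c_0\in(0,1)$ and $C_0>0$, depending only on $d$, with the following property. Let $(u,R)$ be a smooth solution of \eqref{eq:NSR} with $\supp_tR\subset O$. Let $0<\ep\le\ep_0$, $\eta>0$ and $N\geq1$. Then there is a smooth solution $(u+z+w,R')$ of \eqref{eq:NSR} such that $z$, $w$ and $R'$ are supported in time in $O$, and
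\begin{gather}
\|z\|_{L^\infty_tC^N}+\|w\|_{L^1_tL^\infty}+\|\nabla w\|_{L^1_tY^\Theta}+|\supp_tw|\le\eta,\label{eq:p1}\\
\|w\|_{L^2_{t,x}}^2\le\ep\|R\|_{L^1_{t,x}}+\eta,\label{eq:p2}\\
\sup_j\|\Delta_j\nabla w\|_{L^1_tL^\infty}\le C_0\ep,\qquad
\sup_{s>0}s\,\big|\{t:\|\nabla w(t)\|_\infty>s\}\big|\le2\ep,\label{eq:p3}\\
\|R'\|_{L^1_{t,x}}\le(1-c_0\ep)\|R\|_{L^1_{t,x}}+\eta .\label{eq:p4}
\end{gather}
\end{proposition}

\subsection{Proof of Theorem \ref{thm:rigid}}
\begin{proof}
\emph{Regularity.} For each $\beta$, the interval $[0,T]$ is a finite union of intervals to which Proposition \ref{prop:rigid} applies. We use it on these intervals in turn. With $(\beta,r,q)=(0,2,2)$, starting from $u_0$, we get $\sum_j\sup_t\|\Delta_ju(t)\|_2^2<\infty$. So the Littlewood--Paley series converges in $C([0,T];L^2)$.

For almost every $s$ we have $u(s)\in B^1_{\infty,\infty}$. Taking $r=q=\infty$ shows that $u$ is bounded in $C^\beta$ on $[s,T]$ for every $\beta\in(0,1)$. Since $\beta$ is arbitrary, the series also converges in $C([s,T];C^\beta)$. If $\nu=0$, we apply the same conclusion to the weak solution $-u(T-t)$. This proves (1).

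\emph{Energy equality.} Let $0<s<t\le T$. By \eqref{eq:block},
\[
\tfrac12\|S_Nu\|_2^2\Big|_s^t+\nu\int_s^t\|\nabla S_Nu\|_2^2=\int_s^t\!\!\int_{\TT^d}\big(S_N(u\otimes u)-S_Nu\otimes S_Nu\big):\nabla S_Nu .
\]
On $[s,T]$ the solution is bounded in $C^{1/2}$. The commutator estimate of Constantin, E and Titi \cite{CET} then bounds the bracket by $O(2^{-N})$, while $\nabla S_Nu=O(2^{N/2})$. Letting $N\to\infty$ and then $s\to0$ proves (2).

\emph{Uniqueness.} With bounded energy at hand, we can use an estimate with loss of derivatives in the manner of \cite{BC,CMZ}. Let $u,v$ be two solutions with the same datum that satisfy \eqref{eq:KOT}. Put
\[
w=u-v,\qquad w_N=S_Nw,\qquad Y_N=\|w_N\|_2,\qquad a=\|u\|_{B^1_{\infty,\infty}}+\|v\|_{B^1_{\infty,\infty}} .
\]
For $N\ge1$ we have $\partial_tw_N-\nu\Delta w_N+\PP S_N\D(u\otimes w+w\otimes v)=0$. Inspection of the frequency supports gives
\begin{align*}
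S_N\D(u\otimes w+w\otimes v)={}&S_Nu\cdot\nabla w_N+[S_N,S_Nu\cdot\nabla]w_{N+2}+S_N(w_{N+2}\cdot\nabla S_Nv)\\
&+\sum_{k\ge N}S_N\D(\Delta_ku\otimes w_{k+3}+w_{k+3}\otimes\Delta_kv).
\end{align*}
The first term on the right is orthogonal to $w_N$. For divergence-free $U$, moving the derivative onto the kernel of $S_N$ gives $\|[S_N,U\cdot\nabla]f\|_2\lesssim\|\nabla U\|_\infty\|f\|_2$. Also $\|\nabla S_Nu\|_\infty+\|\nabla S_Nv\|_\infty\lesssim Na$. Pairing the equation with $w_N$ therefore yields
\[
Y_N(t)\lesssim\int_0^ta\Big(NY_{N+2}+\sum_{k\ge N}2^{N-k}Y_{k+3}\Big)dt' .
\]
Let $\alpha(t)=\int_0^ta$. Given $\Lambda>0$, let $t_1$ be the largest time with $\Lambda\alpha(t_1)\le1/2$, and set
\[
Z=\sup_{N\ge1}\ \sup_{t\le t_1}e^{-\Lambda N\alpha(t)}Y_N(t).
\]
This is finite by (1). On $[0,t_1]$ we have $Y_{N+n}\le Ze^{\Lambda N\alpha}e^{n/2}$, and $e^{1/2}<2$. Hence
\[
Y_N(t)\le CZ\int_0^tNa\,e^{\Lambda N\alpha}dt'\le C\Lambda^{-1}Ze^{\Lambda N\alpha(t)},
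\]
with $C$ independent of $\Lambda$. The choice $\Lambda=2C$ gives $Z=0$. Finitely many repetitions prove (3).

\emph{Smoothness.} Fix an integer $k>d/2+1$. By the classical local theory \cite{MB}, a smooth datum has a smooth solution $v$ on a maximal interval $[0,T^*)$. It satisfies $\frac{d}{dt}\|v\|_{H^k}\lesssim_k\|\nabla v\|_\infty\|v\|_{H^k}$, and $\|v\|_{H^k}$ is unbounded if $T^*<\infty$. By (3), $v=u$ where both are defined. Splitting into low and high frequencies gives
\[
\|\nabla v\|_\infty\lesssim_k1+\|v\|_{B^1_{\infty,\infty}}\log(e+\|v\|_{H^k}).
\]
So \eqref{eq:KOT} and Gr\"onwall's lemma rule out $T^*\le T$. This proves (4).
\end{proof}

\subsection{Proof of Theorem \ref{thm:flex}}
\begin{proof}
The pair $u_1=v$, $R_1=\mathcal R(\partial_tv-\nu\Delta v+\D(v\otimes v))$ solves \eqref{eq:NSR}, and $\supp_tR_1\subset O$. For $0<\ep\le\ep_0$, to be fixed at the end, set
\[
\ep_n=\ep/n,\qquad r_1=1+\|R_1\|_{L^1_{t,x}},\qquad r_{n+1}=(1-c_0\ep_n/2)r_n .
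\]
Then $r_n\to0$ and, by telescoping, $\sum_n\ep_nr_n=2r_1/c_0$.

Suppose that $(u_n,R_n)$ and $w_1,\dots,w_{n-1}$ have been constructed, with $\|R_n\|_{L^1_{t,x}}\le r_n$. Put $B_n=n+\sum_{l<n}\|w_l\|_{L^\infty_tC^1}$. Let $j_1=0$. For $n\ge2$ use the smoothness of $w_{n-1}$ to choose $j_n>j_{n-1}$ with
\begin{equation}\label{eq:jn}
\|\Delta_j\nabla w_{n-1}\|_{L^1_tL^\infty}\le2^{-n}\ep\qquad\text{for all }j\ge j_n .
\end{equation}
Apply Proposition \ref{prop:flex} with the parameters $\ep_n$, $N=n+1$ and
\[
\eta_n=\ep_n\min\{c_0r_n/2,\ 2^{-n-j_n}B_n^{-1}\}.
\]
This gives $u_{n+1}=u_n+z_n+w_n$ and $R_{n+1}$ with $\|R_{n+1}\|_{L^1_{t,x}}\le r_{n+1}$.

The series $z=\sum z_n$ converges in $L^\infty_tC^N$ for every $N$, and $\|z\|_{L^\infty_tC^2}\le\ep$. Furthermore,
\[
\|w_n\|_{L^2_{t,x}}^2\le2\ep_nr_n,\qquad\sum_{l<n}|\langle w_l,w_n\rangle_{L^2_{t,x}}|\le B_n\eta_n\le2^{-n}.
\]
Expanding the square shows that $w=\sum w_n$ converges in $L^2_{t,x}$. Since $R_n\to0$ in $L^1_{t,x}$, the field $u=v+z+w$ is a weak solution with datum $v(0)$, and it equals $v$ outside $O$. As $\sum|\supp_tw_n|<\infty$, at almost every time only finitely many $w_n$ are nonzero. This proves (1).

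For (2), let $j_n\le j<j_{n+1}$. We use \eqref{eq:jn} when $l<n$, and Bernstein's inequality with \eqref{eq:p1} when $l>n$. Together with \eqref{eq:p3} this gives
\[
\|\Delta_j\nabla w_l\|_{L^1_tL^\infty}\lesssim2^{-l}\ep\quad(l\ne n),\qquad\|\Delta_j\nabla w_n\|_{L^1_tL^\infty}\le C_0\ep_n .
\]
The sum over $l$ is $O(\ep)$. It tends to zero as $j\to\infty$, by dominated convergence and because $\ep_n\to0$. The contribution of $z$ is $O(2^{-j}T\ep)$, and that of $v$ tends to zero.

For (3), let $2B_n\le s<2B_{n+1}$. Up to a null set,
\[
\{\|\nabla w\|_\infty>s\}\subset\{\|\nabla w_n\|_\infty>s/2\}\cup\bigcup_{l>n}\supp_tw_l .
\]
This set has measure at most $4\ep/s+\ep/B_{n+1}\le6\ep/s$. For $s<2B_1=2$ the same bound follows from $\sum\eta_n\le\ep$. Adding $z$, the quantity in (3) is at most $(12+2T)\ep$.

Finally, the integral in (4) is at most $(1+T)\ep$ by \eqref{eq:p1}. It remains to take $\ep$ small in terms of $\delta$, $T$ and $d$.
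\end{proof}

\section{An endpoint interpolation inequality}\label{sec:interp}

Each block of a solution will be bounded in two ways: by the hypothesis \eqref{eq:KOT}, and by an average of the time-integrated stress. The next lemma sums the smaller of the two bounds.

\begin{lemma}\label{lem:interp}
Let $m\ge0$ be measurable on $\RR^d$, let $a>0$ and $J\ge0$, and put
\[
F=\sum_{j\ge J}\min\{a2^{-j},\,2^jL_j*m\}.
\]
Then
\[
\int_{\RR^d}K_JF^2\,dy\lesssim a\int_{\RR^d}K_Jm\,dy .
\]
\end{lemma}
\begin{proof}
The substitution $y\mapsto2^{-J}y$, with $a$ replaced by $4^{-J}a$, reduces the claim to $J=0$. We may assume that $\mathfrak m=\int Km$ is finite.

Put $g_j=4^jL_j*m$. For $s>0$ let $\rho_s(y)$ be the largest number $2^{-j}$, $j\ge0$, for which $g_j(y)>s$, and let $\rho_s(y)=0$ if there is none. Then
\begin{equation}\label{eq:layer}
F=\sum_{j\ge0}2^{-j}\min\{a,g_j\}=\int_0^a\sum_{j\ge0}2^{-j}\mathbf 1_{\{g_j>s\}}\,ds\le2\int_0^a\rho_s\,ds .
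\end{equation}
We claim the weak-type bound
\begin{equation}\label{eq:weaktype}
\int K\rho_s^2\,dy\lesssim\mathfrak m/s .
\end{equation}

Suppose $\rho_s(y)=2^{-j}$. Since $L\lesssim\sum_{n\ge0}2^{-n(2d+6)}\mathbf 1_{B(0,2^n)}$, there is $n\ge0$ such that the ball $B_y=B(y,r_y)$ with $r_y=2^{n-j}$ satisfies
\[
2^{j(d+2)}2^{-n(2d+6)}\int_{B_y}m\gtrsim2^{-n}s,\qquad\text{that is,}\qquad\int_{B_y}m\gtrsim s\,r_y^{d+2}\,2^{n(d+3)} .
\]
Because $j\ge0$, we have $r_y\le2^n$. So the values of $K$ on $5B_y$ differ by a factor of at most $(1+10r_y)^{d+3}\lesssim2^{n(d+3)}$. It follows that
\begin{equation}\label{eq:ball}
\int_{B_y}Km\gtrsim s\,r_y^{d+2}\sup_{5B_y}K\gtrsim s\,r_y^2\int_{5B_y}K .
\end{equation}

Let $\Omega$ be a bounded measurable subset of $\{\rho_s>0\}$. By \eqref{eq:ball}, the radii $r_y$ with $y\in\Omega$ are bounded. Vitali's lemma selects countably many disjoint balls $B_i$ from this family, with radii $r_i$, such that each $B_y$ is contained in some $5B_i$ with $r_y\le2r_i$. Since $\rho_s(y)\le r_y$,
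\[
\int_\Omega K\rho_s^2\le4\sum_ir_i^2\int_{5B_i}K\lesssim\frac1s\sum_i\int_{B_i}Km\le\frac{\mathfrak m}s .
\]
Monotone convergence gives \eqref{eq:weaktype}. By \eqref{eq:layer} and Minkowski's inequality,
\[
\Big(\int KF^2\Big)^{1/2}\lesssim\int_0^a(\mathfrak m/s)^{1/2}ds=2(a\mathfrak m)^{1/2}. \qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{prop:rigid}: estimates in a moving frame}\label{sec:rigid}

We may assume that $u(s)\in B^\beta_{r,q}$. Throughout this section we write
\[
a(t)=\|u(t)\|_{B^1_{\infty,\infty}},\qquad\ep_I=\int_Ia\,dt,\qquad c_j=\|\Delta_ju(s)\|_r,\qquad f_j=\sup_{t\in I}\|\Delta_ju(t)\|_r .
\]
Each $f_j$ is finite, since the Fourier coefficients of $u$ are continuous in time.

\subsection{Defining the frame}
Fix $J\ge0$. The field $S_Ju$ is a divergence-free trigonometric polynomial with continuous coefficients. Let $X$ be its flow,
\[
\partial_tX(t,x)=S_Ju(t,X(t,x)),\qquad X(s,x)=x .
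\]
Each $X(t,\cdot)$ is a volume-preserving diffeomorphism of $\TT^d$. For a fixed label $x\in\TT^d$ define
\[
U(t,y)=u(t,X(t,x)+y)-\partial_tX(t,x),\qquad v_j(t,y)=\Delta_ju(t,X(t,x)+y),
\]
and
\[
m_x(y)=\int_I|U(t,y)|^2dt,\qquad\sigma(x)=\int_{\RR^d}K_Jm_x\,dy .
\]
The periodization of $K_J$ is bounded and $u\in L^2_{t,x}$. Hence $\sigma(x)<\infty$ for every $x$. This finiteness is all that we need to know in advance.

\begin{lemma}\label{lem:duhamel}
For all $t\in I$, $y\in\RR^d$ and $j\ge0$,
\[
\big|v_j(t,y)-\big(e^{\nu(t-s)\Delta}\Delta_ju(s)\big)(x+y)\big|\lesssim2^j(L_j*m_x)(y).
\]
\end{lemma}
\begin{proof}
For a constant vector $V$ we have $\D((u-V)\otimes(u-V))=\D(u\otimes u)-V\cdot\nabla u$. With $V=\partial_tX(t,x)$, equation \eqref{eq:block} and the chain rule give
\[
\partial_tv_j-\nu\Delta v_j=-\Delta_j\PP\D(U\otimes U),
\]
where the operators act in $y$. Now use Duhamel's formula and Lemma \ref{lem:kernel}.
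\end{proof}

\subsection{Estimates for the time-integrated stress}

\begin{lemma}\label{lem:sigma}
If $\ep_I$ is small in terms of $d$, then
\[
\|\sigma\|_r\lesssim\ep_I\Big(\sum_{j\ge J}(2^{-j}c_j)^{1/2}\Big)^2+\ep_I4^{-J}\Big(\sum_{k<J}(2^kf_k)^{1/2}\Big)^2 .
\]
\end{lemma}
\begin{proof}
At any time with $a(t)<\infty$ we have $U=U_{\rm hi}+U_{\rm lo}$, where
\[
U_{\rm hi}=\sum_{j\ge J}v_j,\qquad U_{\rm lo}=\sum_{k<J}d_k,\qquad d_k(t,y)=v_k(t,y)-v_k(t,0).
\]

Let $h_j=L_j*|\Delta_ju(s)|$, so that $\|h_j\|_r\lesssim c_j$. By definition $|v_j|\le a2^{-j}$. By Lemmas \ref{lem:kernel} and \ref{lem:duhamel}, $|v_j|\lesssim h_j(x+y)+2^jL_j*m_x$. Since $\min\{A,B+C\}\le\sqrt{AB}+\min\{A,C\}$,
\[
|U_{\rm hi}|\lesssim a^{1/2}\sum_{j\ge J}\big(2^{-j}h_j(x+y)\big)^{1/2}+\sum_{j\ge J}\min\{a2^{-j},2^jL_j*m_x\}.
\]
For the low frequencies, Bernstein's inequality gives $|d_k|\lesssim a|y|$. Therefore
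\[
|U_{\rm lo}|^2\lesssim a|y|\Big(\sum_{k<J}|d_k|^{1/2}\Big)^2 .
\]

We integrate $|U|^2$ against $K_J(y)\,dy\,dt$ and apply Lemma \ref{lem:interp} at each time. This gives
\begin{equation}\label{eq:absorb}
\sigma(x)\lesssim\ep_I\sigma(x)+\int_Ia(t)\int_{\RR^d}K_J(y)\Big[\Big(\sum_{j\ge J}\big(2^{-j}h_j(x+y)\big)^{1/2}\Big)^2+|y|\Big(\sum_{k<J}|d_k|^{1/2}\Big)^2\Big]dy\,dt .
\end{equation}
Since $\sigma(x)$ is finite, the first term on the right can be absorbed when $\ep_I$ is small.

It remains to take the $L^r$ norm in the label $x$. The triangle inequality in $L^{2r}$ shows that
\[
\Big\|\Big(\sum_j|F_j|^{1/2}\Big)^2\Big\|_r\le\Big(\sum_j\|F_j\|_r^{1/2}\Big)^2 .
\]
Because $X(t,\cdot)$ preserves volume,
\[
\|d_k(t,y)\|_{L^r_x}=\|\Delta_ku(t,\cdot+y)-\Delta_ku(t)\|_r\lesssim|y|2^kf_k .
\]
The lemma now follows from \eqref{eq:absorb}, Minkowski's inequality and the bounds $\int K_J\lesssim1$, $\int K_J|y|^2\lesssim4^{-J}$.
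\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{prop:rigid}}
We use Lemma \ref{lem:duhamel} with $j=J$ and $y=0$. Since $L\le K$, its right-hand side is at most $2^J\sigma(x)$. The flow preserves volume and the heat semigroup contracts $L^r$, so
\[
f_J\le c_J+C2^J\|\sigma\|_r .
\]
Set $x_j=(2^{\beta j}f_j)^{1/2}$ and $y_j=(2^{\beta j}c_j)^{1/2}$. Lemma \ref{lem:sigma} gives, for every $J\ge0$,
\[
x_J\le y_J+C\ep_I^{1/2}\Big(\sum_{j\ge J}2^{-\frac{1+\beta}2(j-J)}y_j+\sum_{k<J}2^{-\frac{1-\beta}2(J-k)}x_k\Big).
\]
Both kernels are summable because $|\beta|<1$. Only the terms $x_k$ with $k<J$ appear on the right. So Young's inequality applies to the finite quantities $\mathcal X_n=\|(x_j)_{j\le n}\|_{\ell^{2q}}$ and gives
\[
\mathcal X_n\le\big(1+C_\beta\ep_I^{1/2}\big)\|(y_j)\|_{\ell^{2q}}+C_\beta\ep_I^{1/2}\mathcal X_n .
\]
If $C_\beta\ep_I^{1/2}\le1/3$, then $\mathcal X_n\le2\|(y_j)\|_{\ell^{2q}}$ for all $n$. Squaring and letting $n\to\infty$ proves \eqref{eq:prop}. \qed

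\section{Concentrated stresses and localized shear waves}\label{sec:blocks}

We turn to the convex integration. The objects in this section do not depend on time.

\subsection{Concentration in space}

\begin{definition}
A \emph{simple field} is a finite sum $Z=\sum_{Q\in\mathcal Q}\chi_QA_Q$ of the following form. The $Q$ are disjoint open cubes in $(0,1)^d$. Each $A_Q$ is a nonzero constant symmetric traceless matrix. Each $\chi_Q\in C_c^\infty(Q)$ satisfies
\begin{equation}\label{eq:chi}
0\le\chi_Q\le1,\qquad\int\chi_Q^2\ge\frac12\int\chi_Q .
\end{equation}
The empty sum is allowed. Note that $\|Z\|_1=\sum_Q|A_Q|\int\chi_Q$.
\end{definition}

\begin{lemma}\label{lem:conc}
Let $\bar R$ be a smooth symmetric matrix field on $\TT^d$, and let $\mu\ge1$. There are a simple field $Z$ and a smooth symmetric field $E$ such that
\[
\PP\D\bar R=\PP\D(Z+E),\qquad\|E\|_1\le\mu^{-1},\qquad\|Z\|_1\le\|\bar R\|_1+\mu^{-1},\qquad\sum_{Q\in\mathcal Q}|Q|\le\mu^{-1}.
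\]
\end{lemma}
\begin{proof}
Removing the trace of $\bar R$ does not change $\PP\D\bar R$ and does not increase $\|\bar R\|_1$. So we assume that $\bar R$ is traceless.

Any smooth symmetric traceless field $V$ is an $L^1$ limit of simple fields whose cubes lie in $\{V\ne0\}$. Indeed, take the cubes of a fine grid that lie in this set, the values of $V$ at their centers, and cutoffs close to their indicator functions. On the remaining cubes $V$ vanishes somewhere, so it is uniformly small there.

Choose a simple field $Z_1=\sum\chi_QA_Q$ with $\|\bar R-Z_1\|_1\le\frac1{4\mu}$. Let $\zeta_Q$ be a unit eigenvector of $A_Q$, with eigenvalue $\alpha_Q$. Let $g\ge0$ be smooth and $1$-periodic, with mean $1$ and $|\{g\ne0\}\cap[0,1]|\le\frac1{2\mu}$. Put
\[
Z_2=\sum_Qg(\kappa\zeta_Q\cdot x)\chi_QA_Q,\qquad h_Q=g(\kappa\zeta_Q\cdot x)-1 .
\]
Since $A_Q\nabla h_Q=\alpha_Q\nabla h_Q$,
\[
\D(h_Q\chi_QA_Q)=\nabla(\alpha_Qh_Q\chi_Q)+h_Q(A_Q-\alpha_Q\mathrm{Id})\nabla\chi_Q .
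\]
Thus $\PP\D(Z_2-Z_1)=\PP\D D$, where $D=\sum_Q\mathcal R\big(h_Q(A_Q-\alpha_Q\mathrm{Id})\nabla\chi_Q\big)$. Apply Lemma \ref{lem:osc} to $g-1$, to $g$ and to $\mathbf 1_{\{g\neq0\}}$. For large $\kappa$ it gives
\[
\|D\|_1\le\tfrac1{4\mu},\qquad\|Z_2\|_1\le\|Z_1\|_1+\tfrac1{4\mu},\qquad|\{Z_2\ne0\}|\le\tfrac1\mu .
\]
Finally choose a simple field $Z$ with cubes in $\{Z_2\ne0\}$ and $\|Z_2-Z\|_1\le\frac1{4\mu}$. Set $E=(\bar R-Z_1)-D+(Z_2-Z)$.
\end{proof}

\subsection{Shear waves adapted to a matrix}
Given $A$, we need a wave that is generated by an oscillating multiple of $A$, and whose own mean stress has a negative component along $A$.

\begin{lemma}\label{lem:geom}
There is $c=c(d)>0$ with the following property. For every nonzero symmetric traceless $A$ there are orthonormal vectors $e,\xi$ and real numbers $b,\gamma$ such that
\[
A\xi=be+\gamma\xi,\qquad c|A|\le b\le|A|,\qquad e\cdot Ae\le-c|A| .
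\]
\end{lemma}
\begin{proof}
Let $\alpha_-<0<\alpha_+$ be the extreme eigenvalues of $A$, with orthonormal eigenvectors $e_\mp$. As $A$ is traceless, $\alpha_+\le(d-1)|\alpha_-|$, and hence $|A|\lesssim|\alpha_-|$. Let $\vartheta\in(0,\pi/2)$ satisfy $\tan^2\vartheta=\frac1{2d}$, and put
\[
e=\cos\vartheta\,e_-+\sin\vartheta\,e_+,\qquad\xi=-\sin\vartheta\,e_-+\cos\vartheta\,e_+ .
\]
Then $A\xi$ lies in the span of $e$ and $\xi$. Moreover $b=e\cdot A\xi=(\alpha_+-\alpha_-)\sin\vartheta\cos\vartheta$, and
\[
e\cdot Ae=\alpha_-\cos^2\vartheta+\alpha_+\sin^2\vartheta\le-\tfrac12|\alpha_-|\cos^2\vartheta. \qedhere
\]
\end{proof}

Let $\chi A$ be one term of a simple field, and let $\lambda\ge1$. With the notation of Lemma \ref{lem:geom}, define
\begin{equation}\label{eq:W}
\begin{gathered}
\kappa=\lambda|A|^{-1/2},\qquad\varphi=\kappa\,\xi\cdot x,\qquad B=\frac{b^2}{2|A|}\,e\otimes e,\\
W=b\,\big[\partial_\xi(\chi\cos\varphi)\,e-\partial_e(\chi\cos\varphi)\,\xi\big],
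\end{gathered}
\end{equation}
where $\partial_\xi$ and $\partial_e$ are directional derivatives. With $c_1=c^3/2$ we have
\begin{equation}\label{eq:B}
|B|\le|A|,\qquad A:B\le-c_1|A|^2 .
\end{equation}

\begin{lemma}\label{lem:wave}
The field $W$ is divergence-free, has zero mean and is supported in $\supp\chi$. For fixed $\chi$ and $A$, the following holds as $\lambda\to\infty$.
\begin{enumerate}
\item $\|\nabla^kW\|_\infty=O(\lambda^{k+1})$ for $k\geq0$. Moreover,
\[
\|\nabla W\|_\infty\le\lambda^2+O(\lambda),\qquad\lambda^{-2}\|W\|_2^2\le|A|\int\chi+O(\lambda^{-1}).
\]
\item There are smooth symmetric fields $D^1,D^2$, tending to zero in $L^1$, such that
\[
W=\PP\D(\chi A\cos\varphi+D^1),\qquad\lambda^{-2}\PP\D(W\otimes W)=\PP\D(\chi^2B+D^2).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertions are immediate from \eqref{eq:W}. Since $\partial_e\varphi=0$,
\begin{equation}\label{eq:Wexp}
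W=-b\kappa\chi\sin\varphi\,e+b\cos\varphi\,(\partial_\xi\chi\,e-\partial_e\chi\,\xi).
\end{equation}
This gives (1), because $b\kappa^2\le\lambda^2$ and $b^2\kappa^2\le|A|\lambda^2$.

From $A\xi=be+\gamma\xi$ we obtain
\[
\D(\chi A\cos\varphi)=-b\kappa\chi\sin\varphi\,e+\nabla(\gamma\chi\cos\varphi)+\cos\varphi\,(A-\gamma\mathrm{Id})\nabla\chi .
\]
Comparing with \eqref{eq:Wexp}, we find $W=\PP W=\PP\D(\chi A\cos\varphi)+\PP(f\cos\varphi)$, where $f$ is a smooth vector field supported in $\supp\chi$ and independent of $\lambda$. We take $D^1=\mathcal R(f\cos\varphi)$ and apply Lemma \ref{lem:osc}.

Next, \eqref{eq:Wexp} gives $\lambda^{-2}W\otimes W=\chi^2B(1-\cos2\varphi)+D^0$, with $D^0$ symmetric and $\|D^0\|_\infty=O(\lambda^{-1})$. Since $B\xi=0$, we have $\D(\chi^2B\cos2\varphi)=\cos2\varphi\,B\nabla\chi^2$. We take $D^2=D^0-\mathcal R(\cos2\varphi\,B\nabla\chi^2)$ and apply Lemma \ref{lem:osc} again.
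\end{proof}

\section{Proof of Proposition \ref{prop:flex}: defining the perturbations and the stress}\label{sec:def}

We divide time into short intervals and collect the stress of each interval into a single burst. We then concentrate that stress in space and add the corresponding waves.

\subsection{Defining the parameters}
Three large parameters are chosen, in the following order.
\begin{itemize}
\item \emph{The number of intervals $M$.} Let $t_i=iT/M$ and $I_i=[t_{i-1},t_i]$ for $1\le i\le M$. From now on $i$ ranges over those indices for which $I_i$ meets $\supp_tR$. For large $M$ these intervals lie in $O$. Put
\[
\bar R_i=\int_{I_i}R\,dt,\qquad\text{so that}\qquad\sum_i\|\bar R_i\|_1\le\|R\|_{L^1_{t,x}} .
\]
\item \emph{The concentration $\mu$.} Lemma \ref{lem:conc} applied to $\bar R_i$ gives $Z_i=\sum_{Q\in\mathcal Q_i}\chi_QA_Q$ and $E_i$. We regard the families $\mathcal Q_i$ as disjoint index sets. Then
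\begin{equation}\label{eq:mass}
\sum_i\sum_{Q\in\mathcal Q_i}|A_Q|\int\chi_Q\le\|R\|_{L^1_{t,x}}+M/\mu .
\end{equation}
\item \emph{The frequency $\lambda\geq2$.} Put $\lambda_i=\lambda^i$ and $\tau_i=\ep\lambda_i^{-2}$. We take $\lambda$ so large that $\tau_i<T/M$. For $Q\in\mathcal Q_i$ let $\varphi_Q$, $B_Q$, $W_Q$, $D^1_Q$ and $D^2_Q$ be given by \eqref{eq:W} and Lemma \ref{lem:wave}, with $\lambda_i$ in place of $\lambda$.
\end{itemize}
Below, $C_{u,R}$ may depend on $u,R,N,\nu,T$, but not on $M,\mu,\lambda$. The symbols $O(\cdot)$ and $o(1)$ refer to the limit $\lambda\to\infty$ with everything else fixed.

\subsection{The perturbations $w$ and $z$}
Fix a nonnegative $\theta\in C_c^\infty((0,1))$ and a nonzero $G\in C_c^\infty((\frac14,\frac34))$ with
\begin{equation}\label{eq:profiles}
\int_0^1\theta=1,\qquad\theta\ge1\text{ on }[\tfrac14,\tfrac34],\qquad|G|\le\tfrac12,\qquad|G'|\le\tfrac12 .
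\end{equation}
We write $\theta_i$, $G_i$ and $G_i'$ for the values of $\theta$, $G$ and $G'$ at $(t-t_{i-1})/\tau_i$. The principal perturbation is
\[
w=\sum_iw_i,\qquad w_i=G_i\sum_{Q\in\mathcal Q_i}W_Q .
\]
The temporal corrector, as in \cite{CL21,CL22}, accounts for the difference between $R$ and its concentrated version:
\[
z=-\PP\D H,\qquad H(t)=\int_0^t\Big(R-\sum_i\tau_i^{-1}\theta_i\bar R_i\Big)dt' .
\]
The integrand has zero integral over each $I_i$ and vanishes outside these intervals. So $H$ vanishes at their endpoints and outside their union. Both $w$ and $z$ are smooth, divergence-free, of zero mean, and supported in time in $O$.

\subsection{The new stress $R'$}
Set $R'=R_{\rm prin}+R_{\rm osc}+R_{\rm lin}$, where
\begin{align*}
R_{\rm prin}&=\sum_i\tau_i^{-1}\sum_{Q\in\mathcal Q_i}\Big[(\theta_i+G_i'\cos\varphi_Q)\chi_QA_Q+\ep G_i^2\chi_Q^2B_Q\Big],\\
R_{\rm osc}&=\sum_i\tau_i^{-1}\Big[\theta_iE_i+\sum_{Q\in\mathcal Q_i}\big(G_i'D_Q^1+\ep G_i^2D_Q^2\big)\Big],\\
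R_{\rm lin}&=u\otimes z+z\otimes u+z\otimes z+(u+z)\otimes w+w\otimes(u+z)-\nu\big(\nabla(z+w)+\nabla(z+w)^T\big).
\end{align*}
This field is smooth, symmetric and supported in time in $O$.

\begin{lemma}
The pair $(u+z+w,R')$ solves \eqref{eq:NSR}.
\end{lemma}
\begin{proof}
The left-hand side of \eqref{eq:NSR} for $u+z+w$ equals
\[
(\PP\D R+\partial_tz)+\partial_tw+\PP\D(w\otimes w)+\PP\D R_{\rm lin}.
\]
By the definition of $z$ and Lemma \ref{lem:conc}, the first bracket is $\sum_i\tau_i^{-1}\theta_i\PP\D(Z_i+E_i)$. The fields $G_iW_Q$ have disjoint supports in space-time, and $\tau_i\lambda_i^2=\ep$. Hence
\[
\partial_tw=\sum_i\tau_i^{-1}G_i'\sum_{Q\in\mathcal Q_i}W_Q,\qquad w\otimes w=\sum_i\tau_i^{-1}\ep G_i^2\sum_{Q\in\mathcal Q_i}\lambda_i^{-2}W_Q\otimes W_Q .
\]
Inserting the identities of Lemma \ref{lem:wave}(2) finishes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop:flex}: estimates on the perturbations}\label{sec:pert}

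\begin{lemma}[Estimate on $z$]\label{lem:z}
We have $\|z\|_{L^\infty_tC^N}\le C_{u,R}/M$.
\end{lemma}
\begin{proof}
Since $H(t_{i-1})=0$ and $\int\tau_i^{-1}\theta_i\,dt=1$, we have $\|H\|_{L^\infty_tC^k}\le2TM^{-1}\|R\|_{L^\infty_tC^k}$ for every $k$. By Sobolev embedding, $\PP\D$ maps $C^{N+d+1}$ boundedly into $C^N$.
\end{proof}

Let $\Gamma(\mu)=\sup_{p\ge1}\mu^{-1/p}/\Theta(p)$. Since $\Theta\ge1$ and $\Theta(p)\to\infty$, we have $\Gamma(\mu)\to0$ as $\mu\to\infty$.

\begin{lemma}[Estimates on $w$]\label{lem:w}
For large $\lambda$ the bounds \eqref{eq:p3} hold, and
\begin{gather*}
\|w\|_{L^1_tL^\infty}+|\supp_tw|=o(1),\qquad\|\nabla w\|_{L^1_{t,x}}\le M/\mu,\qquad\|\nabla w\|_{L^1_tY^\Theta}\le M\Gamma(\mu),\\
\|w\|_{L^2_{t,x}}^2\le\ep\|R\|_{L^1_{t,x}}+M/\mu+o(1).
\end{gather*}
\end{lemma}
\begin{proof}
The field $w_i$ is supported on a time interval of length $\tau_i=\ep\lambda_i^{-2}$ and on a spatial set of measure at most $1/\mu$. By Lemma \ref{lem:wave}(1) and $|G|\le1/2$, for large $\lambda$,
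\begin{equation}\label{eq:wi}
\|w_i\|_{L^\infty_{t,x}}=O(\lambda_i),\qquad\|\nabla w_i\|_{L^\infty_{t,x}}\le\lambda_i^2,\qquad\|\nabla^2w_i\|_{L^\infty_{t,x}}=O(\lambda_i^3).
\end{equation}
In particular $\|\nabla w_i(t)\|_p\le\lambda_i^2\mu^{-1/p}$. Multiplying by $\tau_i$ and summing over at most $M$ indices gives the first line of the lemma. The $L^2$ bound follows from Lemma \ref{lem:wave}(1) and \eqref{eq:mass}.

The $w_i$ have disjoint supports in time and $\lambda\ge2$. Therefore
\[
|\{t:\|\nabla w(t)\|_\infty>s\}|\le\sum_{i:\,\lambda_i^2>s}\ep\lambda_i^{-2}\le2\ep/s .
\]
Finally, \eqref{eq:wi} and Bernstein's inequalities give
\[
\|\Delta_j\nabla w_i\|_{L^1_tL^\infty}\le\min\big\{C\ep,\ C_*2^j\lambda_i^{-1},\ C_*2^{-j}\lambda_i\big\},
\]
where $C=C(d)$ and $C_*$ is independent of $\lambda$ and $j$. For each $j$, at most one index $i$ satisfies $\lambda^{-1/2}<2^j/\lambda_i<\lambda^{1/2}$. So the sum over $i$ is at most $C\ep+C_*M\lambda^{-1/2}$. This proves \eqref{eq:p3} with $C_0=C+1$.
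\end{proof}

\section{Proof of Proposition \ref{prop:flex}: estimates on the new stress}\label{sec:stress}

\subsection{Principal part}
The decrease of the stress comes from this term. We fix
\[
\ep_0=\frac{c_1}2,\qquad c_0=\frac{c_1}4\int_0^1G^2 .
\]

\begin{lemma}[$R_{\rm prin}$ estimate]\label{lem:prin}
For $0<\ep\le\ep_0$,
\[
\|R_{\rm prin}\|_{L^1_{t,x}}\le(1-c_0\ep)\|R\|_{L^1_{t,x}}+M/\mu .
\]
\end{lemma}
\begin{proof}
Fix $i$ and $Q\in\mathcal Q_i$, drop the indices, and use the time variable $s=(t-t_{i-1})/\tau_i$. Put
\[
\varrho(s,x)=\theta(s)+G'(s)\cos\varphi(x).
\]
By \eqref{eq:profiles}, $\varrho\ge0$ everywhere and $\varrho\ge1/2$ on $\supp G$. Since $\int G'=0$, we also have $\int_0^1\varrho\,ds=1$ for every $x$.

For matrices $X\ne0$ and $Y$, concavity of the square root gives
\[
|X+Y|\le|X|+\frac{X:Y}{|X|}+\frac{|Y|^2}{2|X|}.
\]
Where $G\chi\ne0$ we apply this with $X=\varrho\chi A$ and $Y=\ep G^2\chi^2B$. By \eqref{eq:B},
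\[
|\varrho\chi A+\ep G^2\chi^2B|\le\big(\varrho\chi-c_1\ep G^2\chi^2+\ep^2G^4\chi^3\big)|A|\le\big(\varrho\chi-\tfrac12c_1\ep G^2\chi^2\big)|A| .
\]
Where $G\chi=0$ the resulting bound holds with equality. Integrating in $s$ and $x$ and using \eqref{eq:chi}, we see that this cube contributes at most $(1-c_0\ep)|A|\int\chi$. It remains to sum and use \eqref{eq:mass}.
\end{proof}

\subsection{Oscillation and linear errors}

\begin{lemma}[$R_{\rm osc}$ and $R_{\rm lin}$ estimates]\label{lem:err}
We have
\[
\|R_{\rm osc}\|_{L^1_{t,x}}\le M/\mu+o(1),\qquad\|R_{\rm lin}\|_{L^1_{t,x}}\le C_{u,R}/M+2\nu M/\mu+o(1).
\]
\end{lemma}
\begin{proof}
The functions $\tau_i^{-1}\theta_i$, $\tau_i^{-1}|G_i'|$ and $\tau_i^{-1}G_i^2$ have time integrals at most $1$. Also $\|E_i\|_1\le1/\mu$, and the finitely many fields $D^1_Q,D^2_Q$ tend to zero in $L^1$. This gives the first bound.

By Lemma \ref{lem:z}, the terms of $R_{\rm lin}$ that do not contain $w$ contribute at most $C_{u,R}/M$. By Lemma \ref{lem:w}, the others contribute at most
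\[
C_{u,R}\|w\|_{L^1_tL^\infty}+2\nu\|\nabla w\|_{L^1_{t,x}}\le o(1)+2\nu M/\mu. \qedhere
\]
\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{prop:flex}}
First choose $M$ so large that the intervals $I_i$ lie in $O$ and $C_{u,R}/M\le\eta/3$. Next choose $\mu$ so that
\[
(2+2\nu)M/\mu+M\Gamma(\mu)\le\eta/3 .
\]
Last, choose $\lambda$ so large that Lemma \ref{lem:w} applies and the terms $o(1)$ add up to at most $\eta/3$. Lemmas \ref{lem:z} and \ref{lem:w} then give \eqref{eq:p1}--\eqref{eq:p3}, and Lemmas \ref{lem:prin} and \ref{lem:err} give \eqref{eq:p4}. \qed

\end{document}
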